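\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\P{\mathbb P}
\def\fM{\mathfrak M}\def\fE{\mathfrak E}\def\fB{\mathfrak B}\def\fP{\mathfrak P}
\def\fa{\mathfrak a}\def\cM{\mathcal M}\def\cL{\mathcal L}\def\cC{\mathcal C}
\def\ev{\textnormal{ev}}\def\pt{\textnormal{pt}}\def\Fr{\textnormal{Fr}}
\def\tr{\textnormal{tr}}\def\vir{\textnormal{vir}}\def\Re{\textnormal{Re}}
\def\lra{\longrightarrow}\def\wt{\widetilde}\def\ov{\overline}
\def\cH{\check H}\def\fI{\mathfrak i}

\begin{document}

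\title[The real loci of Fano manifolds]{The real loci of Fano manifolds:\\
disk potentials and Comessatti's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Comessatti, an orientable component of a real rational surface is a sphere or a torus.
We prove versions of this statement in every dimension.
Let $L$ be an orientable component of the real locus of a Fano manifold, or of a smooth variety with
a Fano fibration, and assume that its universal cover is spin.
We show that either $L$ is rationally inessential, or $L$ is swept out by real rational curves of
anticanonical degree~2 and is dominated by a circle bundle.
In particular, the simplicial volume of~$L$ vanishes.
For Fano complete intersections and for Fano threefolds with very ample anticanonical class,
an essential~$L$ has a virtually abelian fundamental group of full rank.
These results follow from a formula, previously known for tori, which recovers the quantum period
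of the ambient manifold from the Maslov index~2 disks on any rationally essential monotone Lagrangian
with spin universal cover.
It also implies that every orientable aspherical monotone Lagrangian in~$\P^n$
is finitely covered by a homotopy torus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{intro_sec}

\noindent
Real rational curves serve two purposes in real algebraic geometry.
Their signed counts give lower bounds in enumerative problems, and
their presence restricts the topology of the real locus.
Signed counts require orientations on moduli spaces of real maps.
A real sphere is the double of either a disk with boundary on the real locus or a disk with a crosscap.
The orientation problem is solved in \cite{FOOO,Ge} for the first kind and in~\cite{GZ} for the second.
The two moduli spaces share a wall, along which the boundary circle has shrunk to a point,
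and the real Gromov-Witten invariants of~\cite{GZ2} are defined by gluing across it.
In this paper, we keep this wall as a boundary.
The ordinary Gromov-Witten invariants of the target then appear in Stokes' theorem,
and they turn out to control the topology of the real locus.\\

\noindent
The model for such restrictions is Comessatti's theorem~\cite{Com}:
an orientable component of a real rational surface is a sphere or a torus.
Koll\'ar~\cite{Ko2} described the orientable real loci of uniruled threefolds up to finitely many
unspecified exceptions, which come from possibly singular Fano threefolds.
In dimensions $n\ge3$, Viterbo and Eliashberg showed that a real component of a Fano or uniruled manifold
carries no metric of negative curvature; see \cite{Kh} and \cite[Section~1.7]{EGH}.
Mangolte and Welschinger~\cite{MW} studied Sol manifolds by the same method.
It stretches the neck around the real locus and depends on the geodesics of a special metric.
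It thus does not apply to a connected sum with a hyperbolic summand, for example.
Our results make no assumption on the metric or on the fundamental group.\\

\noindent
Let $L$ be a closed connected oriented $n$-manifold with fundamental group~$\pi$,
universal cover~$\wt L$, and classifying map $j_L\colon L\lra B\pi$.
We call~$L$
\begin{enumerate}[label=$\bullet$,leftmargin=*]
\item \textsf{essential} if $j_{L*}[L]\neq0$ in $H_n(B\pi;\Q)$, and \textsf{inessential} otherwise;
\item \textsf{almost spin} if $\wt L$ is spin;
\item \textsf{torus-like} if $\pi$ contains $\Z^n$ with finite index and
$\wt L$ has the rational homology of a point.
\end{enumerate}
Essentialness is always meant with rational coefficients.
A manifold that maps with nonzero degree to a closed oriented aspherical manifold is essential.
Aspherical manifolds, spin manifolds, and oriented manifolds of dimension at most~3 are almost spin.\\

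\noindent
Let $(X,\omega)$ be a closed symplectic $2n$-manifold. For $d\in\Z^+$ and $A\in\R^+$, define
\begin{equation}\label{Gdfn_e}
G_{d,A}(X)=\sum_{\substack{\beta\in H_2(X;\Z)\\ c_1(\beta)=d,\ \omega(\beta)=A}}
\int_{[\ov\cM_{0,2}(X,\beta)]^{\vir}}\psi_1^{d-1}\,\ev_1^*\pt,
\qquad G_d(X)=G_{d,d}(X),
\end{equation}
and set $G_0(X)=1$.
By the string equation, $G_1(X)=0$, and the summands with $d\ge2$ are the
descendant invariants $\langle\psi^{d-2}\pt\rangle_{0,\beta}$.
If $X$ is Fano and $\omega$ is a K\"ahler form in~$c_1(X)$, then $\sum_d G_d(X)t^d$ is
the \textsf{quantum period} of~$X$; see~\cite{CCGK}.\\

\noindent
Suppose $L\subset X$ is Lagrangian.
We call an $\omega$-compatible almost complex structure~$J$ \textsf{normalized} if
every nonconstant $J$-holomorphic disk with boundary on~$L$ and every nonconstant $J$-holomorphic sphere
has area at least~1, and those of area~1 have Maslov index $\mu=2$.
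The Maslov index of a sphere means~$2c_1$.
If $L$ is oriented and \textsf{monotone}, in the sense that $\omega=\mu/2$ on $\pi_2(X,L)$,
every $J$ is normalized.
For a normalized~$J$ and a spin~$L$, the \textsf{disk potential} $W\in\Z[\pi]$
is the signed count of disks of area~1 through a generic point of~$L$,
each recorded by the class of its boundary.
Let $\tau\colon\Z[\pi]\lra\Z$ take the coefficient of the identity.
If $L$ is only almost spin, the group ring is replaced by a twisted one; see Section~\ref{pot_sec}.

\begin{thm}\label{main_thm}
Let $(X,\omega)$ be a closed symplectic manifold and $L\subset X$ be a closed connected oriented
Lagrangian which is essential and almost spin.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item If $G_{d,A}(X)\neq0$, then for every $\omega$-compatible~$J$ there is a nonconstant
$J$-holomorphic disk with boundary on~$L$, or a nonconstant $J$-holomorphic sphere,
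of area at most~$A/d$.
\item If $W$ is the disk potential of a normalized~$J$, then
\begin{equation}\label{main_e}
\tau\big(W^d\big)=d!\,G_d(X)\qquad\forall\,d\in\Z^+.
\end{equation}
\end{enumerate}
\end{thm}

\noindent
For monotone tori, \eqref{main_e} is Tonkonog's theorem~\cite{To}.
For $X=\P^n$, the first statement gives a disk whose area is at most $1/(n+1)$ times that of a line.
Cieliebak and Mohnke~\cite{CM} obtained this bound for Lagrangians of nonpositive curvature.
Both papers use neck stretching and tangency conditions.
Our proof uses one moduli space of disks and one inequality.
The disks with contractible boundary carry a principal $\pi$-bundle,
whose characteristic class replaces the point constraint.
We then require the first $d-1$ moments of the energy measure to vanish.
By the positivity of the Fej\'er kernel, this rules out all boundary bubbling, except when
$d$ bubbles appear at once at the vertices of a regular polygon.
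These configurations give the left side of~\eqref{main_e}, and the wall gives the right side.\\

\noindent
By a \textsf{real variety} $(X,\phi)$, we mean a smooth connected complex projective variety
with an anti-holomorphic involution; $X^\phi$ denotes its real locus.
A \textsf{Fano fibration} is a surjective morphism $X\lra Y$ onto a projective variety of smaller dimension
such that $-K_X$ is relatively ample.
It is \textsf{real} if it is defined over~$\R$.
This includes Fano manifolds, for which $Y$ is a point, and all Mori fiber spaces with smooth total space.

\begin{thm}\label{real_thm}
Let $(X,\phi)$ be a real variety with a real Fano fibration and
$L$ be an orientable almost spin component of~$X^\phi$.
If $L$ is essential, then $\pi_1(L)$ contains an element~$\gamma$ of infinite order
with finitely many conjugates and with the following properties.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
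\item\label{dom_it} There are a principal circle bundle $M$ over a closed oriented manifold
and a map $M\lra L$ of nonzero degree taking the fibers to loops freely homotopic to~$\gamma$.
\item\label{conic_it} For every $x\in L$, there is a real holomorphic map $u\colon\P^1\lra X$
of anticanonical degree~2 such that the loop $u|_{\R\P^1}$ passes through~$x$ and
is freely homotopic to~$\gamma$.
\end{enumerate}
Whether or not $L$ is essential, its simplicial volume is zero.
If $L$ maps with nonzero degree to a closed oriented aspherical manifold~$N$,
then $\pi_1(N)$ has a nontrivial finite conjugacy class.
\end{thm}

\noindent
Thus, $L$ does not map with nonzero degree to a negatively curved manifold of dimension at least~2,
to a locally symmetric space of noncompact type, or to a Sol manifold.\\

\noindent
For many Fano manifolds, the size of the quantum period forces a sharper conclusion.
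Denote the constant term of a Laurent polynomial~$f$ by~$[f]_0$.
A \textsf{positive mirror} of an $n$-dimensional Fano manifold~$X$ is a Laurent polynomial~$f$
in $n$~variables with nonnegative coefficients, whose Newton polytope contains the origin in its interior,
such that
\begin{equation}\label{mirror_e}
e^{\alpha t}\sum_{d\ge0}G_d(X)t^d=\sum_{d\ge0}[f^d]_0\frac{t^d}{d!}\,,
\qquad\hbox{where}\quad\alpha=[f]_0.
\end{equation}
Positive mirrors exist for toric Fano manifolds and for Fano complete intersections in projective spaces
by~\cite{Gi}; see~\eqref{HV_e}.
By \cite[Theorem~A]{CCGK}, they exist for all 98 families of Fano threefolds with very ample~$-K_X$.
The class of Fano manifolds with a positive mirror is closed under products.

\begin{thm}\label{torus_thm}
Let $(X,\phi)$ be a real Fano manifold such that the complex variety~$X$ has a positive mirror.
Every orientable almost spin component of $X^\phi$ is either inessential or torus-like.
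\end{thm}

\noindent
For surfaces, these are Comessatti's two alternatives.
For threefolds, Theorems~\ref{real_thm} and~\ref{torus_thm} give a list with no exceptional cases.

\begin{cor}\label{three_cor}
Let $(X,\phi)$ be a real threefold with a real Fano fibration.
An orientable component of~$X^\phi$ is either a connected sum of spherical space forms and
copies of $S^1\times S^2$, or an aspherical Seifert manifold.
If $-K_X$ is very ample, it is flat in the second case.
\end{cor}

\noindent
Most of these conclusions do not depend on the involution.

\begin{thm}\label{mono_thm}
Let $X$ be a Fano manifold with a K\"ahler form in~$c_1(X)$ and $L\subset X$ be
a closed connected oriented almost spin monotone Lagrangian.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item All conclusions of Theorem~\ref{real_thm}, other than~\ref{conic_it}, hold for~$L$.
\item If $X$ is a projective space or a complete intersection in one,
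then $L$ is either inessential or torus-like.
If in addition $L$ is aspherical, it is finitely covered by a homotopy torus.
\end{enumerate}
\end{thm}

\noindent
The link between Maslov index~2 disks and large centralizers in~$\pi$ goes back to Fukaya~\cite{Fu}.
It is developed in \cite{Da,EK,Ir,Li} for Lagrangians in~$\C^n$, displaceable Lagrangians,
and Lagrangians in certain Liouville manifolds, mostly under assumptions on the homology of~$\wt L$.
Lemma~\ref{dom_lmm} below uses ideas of Damian~\cite{Da} and of Evans and K\c{e}dra~\cite{EK}.
What is new here is the existence of such disks, and the count~\eqref{main_e},
for all essential~$L$ in a closed target.

\begin{remark}\label{scope_rem}
We do not know whether the almost spin assumption can be dropped,
whether Theorem~\ref{real_thm} holds for all uniruled real varieties,
or whether Theorem~\ref{torus_thm} holds for all Fano manifolds.
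In particular, we do not treat Koll\'ar's exceptions coming from singular Fano threefolds.
Section~\ref{examples_subs} shows that the other main hypotheses are needed.
\end{remark}

\noindent
Section~\ref{pot_sec} defines the disk potential and derives the topological consequences of its nonvanishing.
Section~\ref{moduli_sec} sets up the moduli space of disks with contractible boundary and
computes the contributions of its two boundaries.
Theorems~\ref{main_thm} and~\ref{real_thm} are proved in Section~\ref{pf_sec}.
In Section~\ref{rank_sec}, we bound from below the rank of the group generated by the potential,
prove the remaining statements, and give examples.

\section{Disk potentials}
\label{pot_sec}

\noindent
We first recall how spaces of disks are oriented.
We then define the potential of an almost spin Lagrangian and show in Lemma~\ref{dom_lmm}
that each of its nonconstant terms restricts the topology of~$L$.
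In this section and the next, $L\subset X$ is a closed connected oriented almost spin Lagrangian
and $D\subset\C$ is the closed unit disk.

\subsection{Orientations}
\label{orient_subs}

\noindent
Let $\Fr$ be the bundle of oriented frames of $TL\oplus\R^2$ and $\hat\pi=\pi_1(\Fr)$.
The boundary homomorphism $\pi_2(L)\lra\pi_1(\textnormal{SO}(n+2))$ is given by~$w_2(L)$ and so vanishes.
We thus have a central extension
$$1\lra\{1,\kappa\}\lra\hat\pi\lra\pi\lra1.$$
Define
$$\Lambda=\Z[\hat\pi]\big/(1+\kappa),\qquad
\tau\colon\Lambda\lra\Z,\quad \tau(1)=1,\quad \tau(g)=0~~\forall\,g\in\hat\pi-\{1,\kappa\}.$$
A spin structure on~$L$, if one exists, identifies $\Lambda$ with~$\Z[\pi]$.
Let $*$ be the anti-involution of~$\Lambda$ induced by $g\lra g^{-1}$.
A \textsf{framing} of a loop in~$L$ is a homotopy class of its lifts to~$\Fr$.
Every loop has two framings.
A null-homotopic loop has exactly one framing which is null-homotopic in~$\Fr$; we call it \textsf{canonical}.\\

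\noindent
Let $u\colon(D,\partial D)\lra(X,L)$ be a disk and $D_u$ be its linearized Cauchy-Riemann operator.
A framing of $u|_{\partial D}$ orients $\det D_u$ as follows; see \cite[Section~8.1]{FOOO} and~\cite{Ge}.
Pinching a circle parallel to~$\partial D$ deforms $D_u$ to an operator over the wedge of a disk and a sphere.
The framing stably trivializes the bundle pair over the disk.
The index then splits into a copy of~$T_xL$, by evaluation at a boundary point, and
a complex part of complex dimension~$\mu(u)/2$.
We use the following standard properties; see \cite[Chapter~8]{FOOO} and~\cite{FOOO2}.
\begin{enumerate}[label=(O\arabic*),leftmargin=*]
\item\label{O1} The two framings induce opposite orientations.
\item\label{O2} Gluing a sphere at an interior point adds to the complex part of the index
and so respects the orientations.
The same is true of gluing two disks at boundary points, if the framings are concatenated.
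\item\label{O3} Suppose $\phi$ is an anti-symplectic involution fixing~$L$ and
$\bar u(z)=\phi(u(\bar z))$. The induced isomorphism $\det D_u\approx\det D_{\bar u}$ conjugates
the complex part and so has sign $(-1)^{\mu(u)/2}$.
\end{enumerate}

\subsection{The potential}
\label{pot_subs}

\noindent
By Gromov compactness, the normalized almost complex structures form an open set.
If $J$ is normalized, the disks and spheres of area~1 are simple; see~\cite{Laz} for the disks.
After a small perturbation of~$J$, they are therefore regular.
The space $\cM$ of area~1 disks with one boundary marked point is then an $n$-manifold
with an evaluation map $\ev\colon\cM\lra L$.
A divergent sequence in~$\cM$ has a subsequence converging to a constant disk with one sphere bubble of area~1.
The boundary loops in such a subsequence are eventually null-homotopic.
Since these spheres have $c_1=1$, for a generic~$J$ they meet~$L$ in the image~$S$ of a closed $(n-2)$-manifold.\\

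\noindent
Fix a regular value $x\in L-S$ of~$\ev$ and a frame at~$x$.
The set $\ev^{-1}(x)$ is finite. We represent its elements by disks~$v$ with $v(1)=x$.
Let $\fa\subset\ker D_v$ be the plane of infinitesimal reparametrizations fixing~1.
We orient it by identifying it with~$\C$ via the value of a vector field at~$0\in D$.
Evaluation at~1 identifies $\ker D_v/\fa$ with~$T_xL$.
A lift $g\in\hat\pi$ of the class of $v|_{\partial D}$ is a framing and so orients $\ker D_v$.
Let $\epsilon(v,g)=\pm1$ according as this orientation does or does not agree with that of $\fa\oplus T_xL$.
By~\ref{O1}, the element $\epsilon(v,g)g$ of~$\Lambda$ does not depend on the choice of~$g$.
We define
\begin{equation}\label{Wdfn_e}
W=\sum_{v\in\ev^{-1}(x)}\!\!\epsilon(v,g)\,g\in\Lambda,\qquad n_g=\tau(Wg^{-1})\in\Z.
\end{equation}
The \textsf{support} of~$W$ is the finite set of $g\in\hat\pi$ with $n_g\neq0$.

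\begin{lem}\label{central_lmm}
The element $W$ is central in~$\Lambda$ and is unchanged along paths of normalized almost complex structures.
If $L$ is monotone and is fixed by an anti-symplectic involution~$\phi$, then $W^*=W$.
\end{lem}

\begin{proof}
A generic path of almost complex structures and of frames avoids~$S$, which has codimension~2.
The disks over this path thus form a compact one-dimensional cobordism.
It identifies the two potentials, after the base frames are identified along the path.
For a constant path of almost complex structures and a loop of frames representing $h\in\hat\pi$,
this gives $W=hWh^{-1}$.

The map $v\lra\bar v$ takes $J$-holomorphic disks to $(-\phi^*J)$-holomorphic disks and inverts the boundary class.
It reverses the orientation of~$\fa$ and, by~\ref{O3}, that of $\ker D_v$.
Thus, $\epsilon(\bar v,g^{-1})=\epsilon(v,g)$ and the potential of $-\phi^*J$ is~$W^*$.
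In the monotone case, all compatible almost complex structures are normalized, and they form a connected set.
\end{proof}

\begin{lem}\label{dom_lmm}
Suppose $g$ lies in the support of~$W$ and its image $\gamma\in\pi$ is not trivial.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item The element $\gamma$ has finitely many conjugates.
The subspace $M\subset\cM$ of disks with boundary freely homotopic to~$\gamma$ is
a principal circle bundle over a closed oriented manifold, and $\ev\colon M\lra L$ has nonzero degree.
\item The deck transformation $\gamma$ acts trivially on $H_*(\wt L;\Q)$.
\item If $L$ is essential, $\gamma$ has infinite order.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma~\ref{central_lmm}, $n_g$ depends only on the conjugacy class of~$g$.
This class is therefore finite.
It does not contain~$\kappa g$, since $n_{\kappa g}=-n_g\neq n_g$.
The boundary of each disk in~$M$ thus has exactly one framing conjugate to~$g$, and these framings orient~$M$.
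Since $\gamma\neq1$, $M$~is compact.
A simple disk has no automorphisms, so forgetting the marked point makes~$M$
an oriented circle bundle over a manifold. Such a bundle can be given a principal structure.
The degree of~$\ev$ is $n_g$ times the number of conjugates of~$g$.\\

\noindent
(2) Let $\wt M\subset M\times_L\wt L$ consist of the pairs such that the lift of the boundary loop
starting at the given point $\tilde y\in\wt L$ ends at~$\gamma\tilde y$.
This is a union of components of $M\times_L\wt L$.
The projection $\wt\ev\colon\wt M\lra\wt L$ is proper and has degree~$n_g$.
By Poincar\'e duality, it is surjective on rational homology.
Sliding the marked point once around the boundary is an isotopy of~$\wt M$ from the identity
to a map~$h$ with $\wt\ev\circ h=\gamma\circ\wt\ev$.
Thus, $\gamma_*\wt\ev_*=\wt\ev_*$, and so $\gamma_*$ is the identity.\\

\noindent
(3) Suppose $\gamma$ has finite order.
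A finite conjugacy class of elements of finite order generates a finite normal subgroup $K\subset\pi$
(Dicman's lemma).
The composition $M\lra L\lra B(\pi/K)$ is trivial on the fundamental groups of the fibers of~$M$.
Up to homotopy, it therefore factors through the $(n-1)$-manifold $M/S^1$.
By~(1), $[L]$ then maps to zero in $H_n(B(\pi/K);\Q)\approx H_n(B\pi;\Q)$.
\end{proof}

\section{Disks with contractible boundary}
\label{moduli_sec}

\noindent
This section contains the main argument.
We construct a cohomology class on a moduli space of disks and integrate it over the two parts of the boundary.
Lemma~\ref{Fejer_lmm} localizes the integral over the second part to regular polygons,
and Proposition~\ref{polygon_prp} evaluates it.
Cohomology of moduli spaces means \v{C}ech cohomology with rational coefficients.

\subsection{The moduli space}
\label{moduli_subs}

\noindent
Fix a compatible~$J$, $d\in\Z^+$, and $A\in\R^+$.
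The boundary loop of a nodal disk is the concatenation of its boundary arcs in their cyclic order.
Its free homotopy class is locally constant in the Gromov topology.
Let $\fM$ be the compact space of stable $J$-holomorphic disks with boundary on~$L$ which have
one interior marked point~$z_0$, area~$A$, Maslov index~$2d$, and a null-homotopic boundary loop.
Since there is no boundary marked point, $\fM$ includes the maps whose boundary has shrunk to a point.
They form the subspace
\begin{equation}\label{Edfn_e}
\fE=\bigsqcup_{c_1(\beta)=d,\ \omega(\beta)=A}\!\!\!\ov\cM_{0,2}(X,\beta)\,{}_{\ev_1}\!\!\times_X L.
\end{equation}
The first marked point, which we denote by~$w$, is the shrunken boundary, and the second is~$z_0$.
Let $\fB\subset\fM$ be the subspace of maps with a boundary node.
The subspaces $\fE$ and~$\fB$ are closed and disjoint.\\

\noindent
The \textsf{main component} of $u\in\fM-\fE$ is the disk component which contains~$z_0$
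or to which the tree of spheres containing~$z_0$ is attached.
A \textsf{parametrization} of~$u$ is a biholomorphism of the main component with~$D$
taking $z_0$, or the point of attachment of this tree, to~0.
A parametrization of $u\in\fE$ is a ray in the cotangent line at~$w$.
If $\xi$ is a linear coordinate centered at~$w$ with $\textnormal d\xi$ on this ray,
the nearby parametrized domains are obtained by removing $\{|\xi|<r\}$ and setting $z=r/\xi$.
Let $\wt\fM$ be the compact space of parametrized elements of~$\fM$.
The rotations $z\lra e^{\fI\theta}z$ act on it with finite stabilizers and with quotient~$\fM$.
Thus,
$$\cH^*(\fM)=\cH^*_{S^1}(\wt\fM),$$
and equivariant bundles over~$\wt\fM$ have characteristic classes in~$\cH^*(\fM)$.
We use two such bundles.\\

\noindent
Let $\cL$ be the line bundle whose sections are the functions~$p$ on~$\wt\fM$ with
$p(e^{\fI\theta}\cdot u)=e^{\fI\theta}p(u)$, and set $\psi=c_1(\cL)$.
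Over~$\fE$, the rotation of~$z$ by $e^{\fI\theta}$ multiplies~$\xi$ by $e^{-\fI\theta}$.
A cotangent vector~$a$ at~$w$ thus determines the element $a/\textnormal d\xi$ of~$\cL$, and so
$\psi|_{\fE}=\psi_1$.\\

\noindent
Since the boundary loop of~$u$ is null-homotopic, its lifts to~$\wt L$ form a $\pi$-torsor.
An automorphism of a parametrized stable disk fixes the boundary pointwise.
The boundary loops of nearby maps are uniformly close after reparametrization.
These torsors therefore form an $S^1$-equivariant principal $\pi$-bundle over~$\wt\fM$.
For $c\in H^n(B\pi;\Q)$, denote its characteristic class by $c_{\fM}\in\cH^n(\fM)$.
The boundary loops over~$\fE$ are constant, and so
\begin{equation}\label{cE_e}
c_{\fM}|_{\fE}=\ev_1^*\,j_L^*c.
\end{equation}

\noindent
We orient the determinant lines of the linearized operators by the canonical framings.
This orients the virtual tangent space of~$\wt\fM$.
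We orient $\fM$ so that the generator~$\partial_\theta$ of the rotations, followed by
an oriented basis for~$\fM$, is an oriented basis for~$\wt\fM$.
Boundaries are oriented with the outward normal first.\\

\noindent
We use the following facts from the theory of virtual classes.
The space~$\fM$ has a Kuranishi structure with corners of dimension $n+2d-1$
with boundary $\fE\sqcup\fB$; see \cite[Theorem~1.2]{Liu} and \cite[Section~7.1]{FOOO}.
Its restriction to~$\fE$ is the Kuranishi structure of the fiber product~\eqref{Edfn_e};
see \cite[Sections~3.8.3,\,7.4.1]{FOOO}.
It is oriented by the previous paragraph.
The virtual chain construction of~\cite{FO}, \cite[Appendix~A1]{FOOO}, and~\cite{FOOO3} provides homomorphisms
$$\int_{\fE}\colon\cH^{n+2d-2}(\fE)\lra\Q,\qquad\int_{\fB}\colon\cH^{n+2d-2}(\fB)\lra\Q.$$
A \v{C}ech class is integrated by first extending it to a neighborhood in the Kuranishi charts.
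These homomorphisms have the following properties.
\begin{enumerate}[label=(V\arabic*),leftmargin=*]
\item\label{V1} $\int_{\fE}\eta+\int_{\fB}\eta=0$ for every $\eta\in\cH^{n+2d-2}(\fM)$.
\item\label{V2} $\int_{\fE}$ is the pairing with the virtual class of the fiber product~\eqref{Edfn_e},
taken with the boundary orientation.
\item\label{V3} Suppose $U\subset\fB$ is an open subset consisting of regular maps, and so
is an oriented topological orbifold. On the classes compactly supported in~$U$,
$\int_{\fB}$ is the pairing with the fundamental class of~$U$.
\end{enumerate}
No equivariant virtual class is needed.
The circle action serves only to define cohomology classes on~$\fM$ and to fix signs.\\

\noindent
For the rest of this section, assume that $L$ is essential and choose~$c$ with
$\langle j_L^*c,[L]\rangle=1$. Define
$$V=\cL\oplus\cL^{\otimes2}\oplus\ldots\oplus\cL^{\otimes(d-1)},\qquad
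\eta=c_{\fM}\,e(V)=(d-1)!\,c_{\fM}\,\psi^{d-1}\in\cH^{n+2d-2}(\fM).$$

\begin{lem}\label{E_lmm}
With the notation as above, $\int_{\fE}\eta=(d-1)!\,G_{d,A}(X)$.
\end{lem}

\begin{proof}
Near~$\fE$, a parametrized disk is obtained by gluing a sphere to the center of a constant disk
with a complex gluing parameter~$re^{\fI\theta}$.
By~\ref{O2}, $\wt\fM$ is oriented by $(\partial_r,\partial_\theta)$ followed by the orientation
of the fiber product determined by the complex structures and the orientation of~$L$.
Thus, $\fM$ is oriented by $-\partial_r$ followed by the latter orientation.
Since $-\partial_r$ points outward, this is the boundary orientation of~$\fE$.
The class $j_L^*c$ is the point class of~$L$, and its pushforward to~$X$ is the point class of~$X$.
The claim now follows from \ref{V2}, \eqref{cE_e}, and $\psi|_{\fE}=\psi_1$.
\end{proof}

\subsection{Moments of the energy measure}
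\label{moment_subs}

\noindent
Let $u$ be a parametrized element of $\fM-\fE$.
Collapse each tree of bubbles to the point of the main component~$D$ where it is attached.
The pushforward of $u^*\omega$ is a positive measure~$\nu_u$ on~$D$ of total mass~$A$.
A tree of bubbles contributes an atom whose mass is its area.
Since Gromov convergence preserves energy, $\nu_u$ depends continuously on~$u$ in the weak topology.
The \textsf{moments}
$$p_l(u)=\int_Dz^l\,\textnormal d\nu_u$$
are thus continuous sections of~$\cL^{\otimes l}$, and
$s=(p_1,\ldots,p_{d-1})$ is a continuous section of~$V$ over $\fM-\fE$.

\begin{lem}\label{Fejer_lmm}
Let $\nu$ be a positive measure on~$D$ of total mass~$A$ such that
$\int z^l\,\textnormal d\nu=0$ for $l=1,\ldots,d-1$.
If $\nu(\{z_*\})\ge A/d$ for some $z_*\in\partial D$, then
$\nu$ consists of $d$ atoms of mass~$A/d$ at the points $z_*e^{2\pi\fI j/d}$.
\end{lem}

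\begin{proof}
We can assume that $z_*=1$. The harmonic function
$$K(z)=1+2\,\Re\sum_{l=1}^{d-1}\Big(1-\frac ld\Big)z^l$$
restricts on~$\partial D$ to the Fej\'er kernel $|1+z+\ldots+z^{d-1}|^2/d$.
It is therefore nonnegative on~$D$ and vanishes exactly at the $d$-th roots of unity other than~1.
Since $K(1)=d$,
$$A=\int_DK\,\textnormal d\nu\ge d\,\nu(\{1\})\ge A.$$
Equality holds throughout, and so $\nu$ is supported on the $d$-th roots of unity.
The vanishing of the moments then implies that the $d$ masses are equal.
\end{proof}

\begin{prop}\label{polygon_prp}
If $J$ is normalized and generic and $A=d$, then $\int_{\fB}\eta=-\tau(W^d)/d$.
\end{prop}

\begin{proof}
(1) We first find the zero set~$\fP$ of $s|_{\fB}$.
If $u\in\fB$, some tree of bubbles is attached to the main component at a boundary point.
By stability it is not constant, and so its area is at least~1.
By Lemma~\ref{Fejer_lmm}, $s(u)=0$ if and only if $\nu_u$ consists of $d$ unit atoms
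at the vertices of a regular polygon inscribed in~$\partial D$.
In this case, the main component is constant and contains~$z_0$,
and a stable disk of area~1 is attached at each vertex.
Let $\ev\colon\fP\lra L$ be the value on the main component.

Put $\zeta=e^{2\pi\fI/d}$. Let $\fP'\subset\wt\fM$ consist of the parametrized elements of~$\fP$
with vertices $\zeta,\zeta^2,\ldots,\zeta^d$.
Then $\fP=\fP'/\Z_d$, and so $\cH^*(\fP)$ injects into $\cH^*(\fP')$.
Evaluating a lift of the boundary loop at $e^{\pi\fI/d}\in\partial D$
identifies the principal $\pi$-bundle over~$\fP'$ with $\ev^*\wt L$. Thus,
\begin{equation}\label{cP_e}
c_{\fM}|_{\fP}=\ev^*j_L^*c.
\end{equation}

\noindent
(2) Let $x\in L$ be as in~\eqref{Wdfn_e} and $\fP_x=\ev^{-1}(x)\subset\fP$.
Since $x\notin S$, the preimage $\fP'_x\subset\fP'$ of~$\fP_x$ is the finite set of tuples $(v_1,\ldots,v_d)$
of disks counted by~\eqref{Wdfn_e} whose boundary classes have trivial product in~$\pi$.

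The section~$s$ lifts $e(V)|_{\fB}$ to a class $e(V,s)\in\cH^{2d-2}(\fB,\fB-\fP)$.
Extend $\ev$ continuously to a neighborhood of~$\fP$ in~$\fB$.
By the continuity of \v{C}ech cohomology, \eqref{cP_e} holds on a smaller neighborhood.
The class $j_L^*c$ is the image of the orientation generator $o_x\in H^n(L,L-x;\Q)$.
By excision, $\eta|_{\fB}$ is therefore the image of
$$e(V,s)\cup\ev^*o_x\in\cH^{n+2d-2}(\fB,\fB-\fP_x).$$
The elements of~$\fP_x$ are regular, because constant disks are regular and
evaluation $\ker D_{v_j}\lra T_xL$ is onto for each~$j$.
By~\ref{V3}, $\int_{\fB}\eta$ is the sum over~$\fP_x$ of the local degrees of $(s,\ev)$,
each divided by the order of the automorphism group.
Equivalently, it is $1/d$ times the sum of the local degrees over~$\fP'_x$.
Any two extensions of~$\ev$ are homotopic relative to~$\fP$ near~$\fP$,
so the local degrees do not depend on the extension.\\

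\noindent
(3) Fix $(v_1,\ldots,v_d)\in\fP'_x$, with $v_j$ attached at~$\zeta^j$.
Parametrize $v_j$ so that it is an immersion at~0.
Choose a small submanifold $H_j\subset X$ of codimension~2 transverse to~$v_j$ at~$v_j(0)$.
Each nearby $u\in\wt\fM$ has a unique nearby point mapped to~$H_j$.
Let $z_j(u)\in D$ be its image under the collapsing map.
Thus, $z_j(u)\in\partial D$ exactly when the $j$-th boundary node is present, and then $z_j(u)$ is this node.
Let $y(u)\in L$ be the value of~$u$ at $e^{\pi\fI/d}z_d/|z_d|$.

The points $z_j$ are coordinates on the moduli space of the marked parametrized domains near this corner.
By the gluing theorem for regular configurations (see \cite[Section~4]{BC} and \cite[Section~7.2]{FOOO}),
$$(z_1,\ldots,z_d,y)\colon\wt\fM\supset\wt U\lra D^d\times L$$
is a homeomorphism from a neighborhood~$\wt U$ of our configuration onto a neighborhood
of $(\zeta,\ldots,\zeta^d,x)$. It commutes with small rotations.
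We use $y$ as the extension of~$\ev$.

Choose lifts $g_j\in\hat\pi$ of the boundary classes of the disks~$v_j$ with $g_1\cdots g_d=1$.
Their concatenation is the canonical framing.
The plane~$\fa$ of~$v_j$ moves the point~$z_j$ in an orientation-preserving way.
By~\ref{O2}, the orientation of~$\wt\fM$ in this chart is therefore
\begin{equation}\label{sign_e}
\epsilon=\prod_{j=1}^d\epsilon(v_j,g_j)=\tau\bigg(\prod_{j=1}^d\epsilon(v_j,g_j)\,g_j\bigg)
\end{equation}
times the standard orientation of $D^d\times L$.\\

\noindent
(4) For $u\in\wt U$ lying over~$\fB$ and $t\in[0,1]$, let
$$\nu_{u,t}=(1-t)\,\nu_u+t\sum_{j=1}^d\delta_{z_j(u)}.$$
This is a positive measure of mass~$d$.
Some $z_j(u)$ lies on~$\partial D$, and $\nu_{u,t}$ has an atom of mass at least~1 there.
If the first $d-1$ moments of $\nu_{u,t}$ vanish, it is a regular polygon of unit atoms by Lemma~\ref{Fejer_lmm}.
For $t<1$, it follows that $\nu_u$ is supported on~$\partial D$, and so all $d$ nodes are present.
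For $t=1$, all $d$ nodes are present as well.
In either case, $\nu_u=\sum_j\delta_{z_j(u)}=\nu_{u,t}$ and $u$ lies over~$\fP$.
This homotopy thus preserves the zero set.
In computing the local degree, we can therefore replace~$s$ by
$$(q_1,\ldots,q_{d-1}),\qquad\hbox{where}\quad q_l=z_1^l+\ldots+z_d^l.$$

Since the points $\zeta^j$ are distinct, $(q_1,\ldots,q_d)$ are holomorphic coordinates on~$\C^d$
near $(\zeta,\ldots,\zeta^d)$.
A slice for the rotations is given by $q_d=\rho\in\R^+$.
In this slice, the set $\{q_1=\ldots=q_{d-1}=0,\ y=x\}$ is the transversely cut out arc
$$z_j=(\rho/d)^{1/d}\zeta^j,\qquad\rho\le d.$$
It meets the boundary only at its endpoint $\rho=d$, where $\partial_\rho$ points outward.
Along this arc, $\wt\fM$ is oriented by $\epsilon$ times $(\partial_\rho,\partial_\theta)$
followed by the coordinates $(q_1,\ldots,q_{d-1},y)$.
Thus, $\fM$ is oriented by $-\epsilon$ times $\partial_\rho$ followed by these coordinates.
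The local degree on the boundary is therefore~$-\epsilon$.
By~\eqref{Wdfn_e} and~\eqref{sign_e}, the sum of the signs~$\epsilon$ over~$\fP'_x$ is~$\tau(W^d)$.
\end{proof}

\section{Proofs of main statements}
\label{pf_sec}

\noindent
Theorem~\ref{main_thm} follows by comparing the two boundary integrals.
To apply it to real varieties, we then find a K\"ahler form for which the given complex structure
is normalized and some $G_d(X)$ is nonzero.

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{main_thm}}}]
By \ref{V1} and Lemma~\ref{E_lmm},
$$(d-1)!\,G_{d,A}(X)=-\int_{\fB}\eta.$$
Suppose all nonconstant $J$-holomorphic disks and spheres have area greater than~$A/d$.
For every $u\in\fB$, the measure~$\nu_u$ then has a boundary atom of mass greater than~$A/d$.
By Lemma~\ref{Fejer_lmm}, $s$ has no zeros on~$\fB$.
Thus, $e(V)|_{\fB}=0$ and $G_{d,A}(X)=0$. This proves~(1).
For~(2), perturb $J$ to a generic normalized almost complex structure and apply Proposition~\ref{polygon_prp}.
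\end{proof}

\begin{lem}\label{Fano_lmm}
Let $\varpi\colon X\lra Y$ be a Fano fibration of a smooth projective $n$-fold.
There are a K\"ahler form~$\omega$ on~$X$ and an integer $d\ge2$ such that
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item $\omega(C)=c_1(C)$ for every irreducible curve~$C$ contracted by~$\varpi$, and
$\omega(C)>2n+2$ for every other irreducible curve;
\item $G_d(X)>0$.
\end{enumerate}
If $\varpi$ is real, we can take $\phi^*\omega=-\omega$.
If $Y$ is a point, we can take any K\"ahler form in~$c_1(X)$.
\end{lem}

\begin{proof}
(1) Choose an ample class~$h$ on~$Y$, real if $\varpi$ is real, so that $-K_X+\varpi^*h$ is ample.
Let $\omega$ be a K\"ahler form in the class $c_1(X)+(2n+3)\varpi^*h$.
In the real case, replace it by $(\omega-\phi^*\omega)/2$.\\

\noindent
(2) Let $x\in X$ be a very general point.
Every rational curve through~$x$ is then free \cite[II.3.11]{Ko1}.
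By Mori's theorem \cite[V.1.6]{Ko1}, the fiber of~$\varpi$ through~$x$
contains a rational curve through~$x$ of anticanonical degree at most $n+1$.
Let $d$ be the smallest degree of a rational curve through~$x$ in this fiber; by freeness, $d\ge2$.

By~(1), every stable map of area~$d$ lies in a fiber of~$\varpi$.
If it has genus~0 and one marked point, mapped to~$x$, then the minimality of~$d$ implies
that its domain is~$\P^1$ and that it is birational onto its image.
By freeness, these maps form a nonempty smooth projective variety~$N$ of pure dimension $d-2$,
which is cut out transversely. Thus,
$$G_d(X)=\int_N\psi_1^{d-2}.$$
Let $\cC\lra N$ be the universal $\P^1$-bundle, $\sigma\subset\cC$ be the marked section, and
$e\colon\cC\lra X$ be the universal map.
The class $e^*[\omega]$ has degree~$d$ on the fibers and vanishes on~$\sigma$.
Since $\sigma|_\sigma=-\psi_1$, it equals $d(\sigma+\psi_1)$.
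Using $(\sigma+\psi_1)\sigma=0$, we obtain
$$\int_{\cC}e^*\omega^{d-1}=d^{d-1}\int_N\psi_1^{d-2}.$$
The curves of~$N$ cannot break.
By bend-and-break \cite[II.5.5]{Ko1}, only finitely many of them pass through any point other than~$x$.
Thus, $e$ is generically finite on each component of~$\cC$, and the left side is positive.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Theorems~\ref{real_thm} and~\ref{mono_thm}(1)}}]
Take $\omega$ and~$d$ as in Lemma~\ref{Fano_lmm}.
In the monotone case, every~$J$ is normalized.
In the real case, a holomorphic disk~$u$ with boundary on~$L$ doubles to a real holomorphic sphere
with twice the area and with $c_1=\mu(u)$.
If this sphere lies in a fiber, the area of~$u$ is $\mu(u)/2$, which is an integer because $L$ is orientable.
Otherwise, the area of~$u$ exceeds $n+1$.
The spheres are handled directly by Lemma~\ref{Fano_lmm}(1).
The complex structure~$J_0$ of~$X$ is thus normalized.

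Suppose $L$ is essential. By Theorem~\ref{main_thm},
$$\tau(W^d)=d!\,G_d(X)\neq0,\qquad\tau(W)=G_1(X)=0.$$
The support of~$W$ therefore contains an element whose image $\gamma\in\pi$ is not trivial.
By Lemma~\ref{dom_lmm}, $\gamma$ has infinite order, has finitely many conjugates, and satisfies~\ref{dom_it}.

In the real case, choose generic almost complex structures $J_k$ converging to~$J_0$.
By Lemma~\ref{central_lmm}, they have the same potential for all large~$k$.
A map of nonzero degree is onto.
Every $x\in L$ thus lies on the boundary of a $J_k$-holomorphic disk of area~1
whose boundary is freely homotopic to~$\gamma$.
Since $\gamma\neq1$, a subsequence converges to a smooth $J_0$-holomorphic disk.
Its double is the map required in~\ref{conic_it}.

The simplicial volume of~$L$ is the $\ell^1$-seminorm of $j_{L*}[L]$ by Gromov's mapping theorem~\cite{Gr}.
It thus vanishes if $L$ is inessential.
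If $L$ is essential, it vanishes by~\ref{dom_it},
because a closed manifold with a free circle action has zero simplicial volume~\cite{Gr,Ya}.

Finally, suppose $L\lra N$ has nonzero degree and $N$ is aspherical.
Then $L$ is essential and the image of~$\pi$ has finite index in~$\pi_1(N)$.
The image of~$\gamma$ therefore has finitely many conjugates.
It is not trivial, since otherwise the map $M\lra N$ of nonzero degree would factor,
up to homotopy, through~$M/S^1$.
\end{proof}

\section{The rank of the potential}
\label{rank_sec}

\noindent
The support of~$W$ generates a virtually abelian group.
We show that $L$ is torus-like if the rank~$r$ of this group is at least~$n$.
By~\eqref{main_e}, the numbers $d!\,G_d(X)$ are integrals over an $r$-dimensional torus.
We deduce that $r\ge n$ from their growth in the real case and
from their monodromy for complete intersections.

\subsection{Reduction to a lattice}
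\label{lattice_subs}

\noindent
Let $L$ be oriented and almost spin, and let $W$ be the potential of a normalized~$J$.
Denote by $\hat N\subset\hat\pi$ the subgroup generated by~$\kappa$ and the support of~$W$.
It has finitely many generators, each with finitely many conjugates, and so its center has finite index.
We can thus choose a central subgroup $\Gamma\approx\Z^r$ of finite index in~$\hat N$.
Since $\Gamma$ is torsion-free, it injects into~$\pi$.

\begin{prop}\label{rank_prp}
We have $H_q(\wt L;\Q)=0$ for all $q>n-r$.
In particular, $r\le n$. If $r=n$, then $L$ is torus-like.
\end{prop}

\begin{proof}
By Lemma~\ref{dom_lmm}(2), $\Gamma$ acts trivially on $H_*(\wt L;\Q)$.
Let $m$ be the largest integer with $H_m(\wt L;\Q)\neq0$.
In the spectral sequence
$$E^2_{p,q}=H_p\big(\Gamma;H_q(\wt L;\Q)\big)\Longrightarrow H_{p+q}\big(\wt L/\Gamma;\Q\big),$$
the terms with $p>r$ or $q>m$ vanish, and $E^2_{r,m}\approx H_m(\wt L;\Q)$.
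Thus, $H_{r+m}(\wt L/\Gamma;\Q)\neq0$, and so $r+m\le n$.
If $r=n$, then $m=0$ and the connected $n$-manifold $\wt L/\Gamma$ has nonzero top homology.
It is therefore compact, and $\Gamma$ has finite index in~$\pi$.
\end{proof}

\noindent
Let $\Lambda_0=\C[\hat N]/(1+\kappa)$; it contains~$W$.
It is a free module over the central subring $\C[\Gamma]=\C[x_1^{\pm1},\ldots,x_r^{\pm1}]$.
A basis is given by representatives for the $m$ cosets of $\{1,\kappa\}\times\Gamma$ in~$\hat N$.
Left multiplication by $a\in\Lambda_0$ is thus an $m\times m$ matrix $\rho_a(x)$ of Laurent polynomials.
For $g\in\hat N$, each row and column of~$\rho_g$ has one nonzero entry, which is a monomial up to sign.
Its diagonal vanishes unless $g\in\{1,\kappa\}\times\Gamma$, in which case it is a scalar matrix.
It follows that
\begin{equation}\label{trace_e}
\tau(a)=\frac1m\int_{T^r}\tr\,\rho_a(x)\,\textnormal dx\qquad\forall\,a\in\Lambda_0,
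\end{equation}
where $\textnormal dx$ is the Haar probability measure on the unit torus $T^r\subset(\C^*)^r$.
The matrices $\rho_g(x)$ with $x\in T^r$ are unitary.
Thus, $\rho_W(x)$ is Hermitian on~$T^r$ if $W^*=W$.

\subsection{Lower bounds on the rank}
\label{bound_subs}

\noindent
The computations of quantum periods in \cite{Gi,CCGK} use the algebraic definition of Gromov-Witten invariants.
It agrees with the symplectic one; see~\cite{LT}.

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{torus_thm}}}]
Suppose $L$ is essential. Choose a K\"ahler form in~$c_1(X)$ with $\phi^*\omega=-\omega$;
by doubling, $L$ is then monotone.
Let $f$ and~$\alpha$ be as in~\eqref{mirror_e} and put $a=W+\alpha$.
By~\eqref{main_e}, $\tau(a^d)=[f^d]_0$ for all~$d$.

Rescaling the variables, we can assume that the minimum~$T$ of~$f$ on $(\R^+)^n$ is attained at $(1,\ldots,1)$.
The coefficients of $f/T$ are then the step probabilities of an $n$-dimensional random walk
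on~$\Z^n$ with finite range and mean zero.
The probability that it is at the origin at time~$d$ is $[f^d]_0/T^d$.
By the local limit theorem \cite[Section~7]{Sp},
\begin{equation}\label{walk_e}
\tau(a^d)\le C\,T^dd^{-n/2},\qquad\limsup_{d\to\infty}\tau(a^d)^{1/d}=T.
\end{equation}

By Lemma~\ref{central_lmm}, $\rho_a(x)$ is Hermitian for $x\in T^r$.
Let $R$ be the maximum of its operator norm on~$T^r$.
By~\eqref{trace_e}, $\tau(a^d)\le R^d$, and so $T\le R$.
Choose $x_0\in T^r$ and a unit eigenvector~$v$ of $\rho_a(x_0)$ with eigenvalue~$\pm R$.
The function $|\langle\rho_a(x)v,v\rangle|$ is smooth near~$x_0$ and has its maximum~$R$ there.
It is therefore at least $R(1-C'|x-x_0|^2)$ near~$x_0$.
For even~$d$, integration over the ball of radius $d^{-1/2}$ around~$x_0$ gives
$$\tau(a^d)\ge\frac1m\int_{T^r}\big|\langle\rho_a(x)v,v\rangle\big|^d\,\textnormal dx\ge C''R^dd^{-r/2}$$
for some $C''>0$ and all large~$d$.
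Comparing with~\eqref{walk_e}, we find that $R=T$ and $r\ge n$.
The claim now follows from Proposition~\ref{rank_prp}.
\end{proof}

\noindent
Let $X\subset\P^N$ be a Fano complete intersection of degrees $a_1,\ldots,a_k\ge2$, with $k\ge0$.
Its dimension is $n=N-k$. Put $i=N+1-\sum_ja_j\ge1$.
By Givental's mirror theorem~\cite{Gi},
\begin{equation}\label{Giv_e}
e^{\alpha t}\sum_{d\ge0}G_d(X)t^d=\sum_{l\ge0}\frac{\prod_j(a_jl)!}{(l!)^{N+1}}\,t^{il},
\end{equation}
where $\alpha=\prod_ja_j!$ if $i=1$ and $\alpha=0$ otherwise.
By the multinomial theorem, a positive mirror of~$X$ is thus given by the well-known polynomial
\begin{equation}\label{HV_e}
f=y_1+\ldots+y_{i-1}+\frac1{y_1\cdots y_{i-1}}
\prod_{j=1}^k\frac{(1+x_{j,1}+\ldots+x_{j,a_j-1})^{a_j}}{x_{j,1}\cdots x_{j,a_j-1}}\,.
\end{equation}

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{mono_thm}(2)}}]
We can assume that $n\ge2$ and that $L$ is essential.
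Put $b=(W+\alpha)^i$. By~\eqref{main_e} and~\eqref{Giv_e},
$$F(t)\equiv\sum_{l\ge0}\tau(b^l)\,t^l=\sum_{l\ge0}\frac{(il)!\prod_j(a_jl)!}{(l!)^{N+1}}\,t^l.$$
We compare two descriptions of the local system~$\mathcal F$ spanned by the analytic continuations of~$F$.\\

\noindent
(1) The ratio of consecutive coefficients of~$F$ is a constant times
$\prod_{s=1}^n(l+\theta_s)/(l+1)^n$.
Here $\theta_1,\ldots,\theta_n\in(0,1)$ are the fractions $p/i$ with $0<p<i$ and $p/a_j$ with $0<p<a_j$.
After rescaling~$t$, $F$ is thus the hypergeometric series
${}_nF_{n-1}(\theta_1,\ldots,\theta_n;1,\ldots,1;t)$.
No~$\theta_s$ is an integer.
By \cite[Section~3]{BH}, the monodromy representation of its differential equation is irreducible of rank~$n$,
and the local monodromy at $t=0$ is a single unipotent Jordan block.
In particular, this representation is~$\mathcal F$.\\

\noindent
(2) By~\eqref{trace_e}, for small~$t$
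$$F(t)=\frac1m\int_{T^r}\tr\big(1-t\rho_b(x)\big)^{-1}\,\textnormal dx.$$
Let $Z_t\subset(\C^*)^r$ be the zero set of $\det(1-t\rho_b(x))$ and $U_t$ be its complement.
Outside a finite set of values of~$t$, these varieties form topologically locally trivial families,
and $\dim Z_t\le r-1$.
The function~$F$ is the integral of a holomorphic family of $r$-forms on~$U_t$ over a flat family of cycles.
Thus, $\mathcal F$ is a subquotient of the local system $H_r(U_t;\C)\approx H^r_c(U_t;\C)$.
In the exact sequence
$$H^{r-1}_c(Z_t;\C)\lra H^r_c(U_t;\C)\lra H^r_c\big((\C^*)^r;\C\big),$$
the last local system is constant.
Since $\mathcal F$ is irreducible of rank $n\ge2$, it is a subquotient of the first.

We now use resolution of singularities over~$\C(t)$, the long exact sequences of cohomology
with compact supports, and induction on the dimension.
They show that, outside a finite set, every irreducible subquotient of $H^*_c(Z_t;\C)$
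is a subquotient of the cohomology of a smooth projective family of relative dimension at most $r-1$.
By the monodromy theorem~\cite{La} and Poincar\'e duality,
the Jordan blocks of the local monodromies of such a family have size at most~$r$.
By~(1), $r\ge n$. Thus, $L$ is torus-like by Proposition~\ref{rank_prp}.
An aspherical~$L$ is essential, and its finite cover $\wt L/\Gamma$ is then a homotopy torus.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Corollary~\ref{three_cor}}}]
We use geometrization and its standard consequences; see~\cite{AFW}.
An orientable 3-manifold~$L$ is spin.
If it is inessential, it has no aspherical prime summand and is thus a connected sum of the stated form.
Suppose it is essential, and let $\gamma$ be as in Theorem~\ref{real_thm}.
The only nontrivial free product with a nontrivial finite conjugacy class is $\Z_2*\Z_2$,
which has no rational homology in degree~3.
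Thus, $L$ is prime and so aspherical.
The centralizer of~$\gamma$ defines a finite cover of~$L$ whose fundamental group has a nontrivial center.
This cover is Seifert fibered, and so is~$L$.
If $-K_X$ is very ample, $\pi$ is virtually~$\Z^3$ by Theorem~\ref{torus_thm}, and so $L$ is flat.
\end{proof}

\subsection{Some examples}
\label{examples_subs}

\noindent
The first two examples concern the hypotheses of our results.
The third illustrates Corollary~\ref{three_cor} in a case where the real locus
is a Seifert manifold with three multiple fibers.

\begin{example}
The real locus~$S^2$ of the quadric surface is monotone, spin, and inessential.
Its minimal Maslov number is~4, and so $W=0$, while $G_2(\P^1\times\P^1)=2$.
Thus, \eqref{main_e} fails for inessential Lagrangians.
The blowup of~$\P^2$ at two real points is Fano, and its real locus is a non-orientable hyperbolic surface.
Orientability is therefore needed in Theorems~\ref{real_thm} and~\ref{torus_thm}.
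By~\cite{EEMS}, $N\#(S^1\times S^2)$ is a Lagrangian submanifold of~$\C^3$, and so of~$\P^3$,
for every closed orientable 3-manifold~$N$.
Taking $N$ hyperbolic shows that monotonicity is needed in Theorem~\ref{mono_thm}.
\end{example}

\begin{example}
Let $C$ be a curve of genus at least~2, and let $Y=C\times\ov C$ with the involution exchanging the factors.
The real locus of the Fano fibration $Y\times\P^1\lra Y$ is $C\times S^1$.
It is essential, but not torus-like.
Thus, Theorem~\ref{torus_thm} does not extend to all Fano fibrations.
By Theorem~\ref{mono_thm}, $C\times S^1$ is not a monotone Lagrangian in~$\P^3$ or
in any three-dimensional Fano complete intersection.
\end{example}

\begin{example}
One deformation class of real cubic threefolds has as its real locus
a Seifert manifold with three multiple fibers; see~\cite{FK}.
By Corollary~\ref{three_cor}, its base orbifold cannot be hyperbolic.
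Such a cubic can be written down explicitly.
With coordinates $(x,z,w)\in\R\times\C\times\C$ on~$\R^5$, let $L\subset\R\P^4$ be given by
$$x\big(|z|^2-|w|^2-x^2\big)+\Re\big(z\bar w^2\big)=0.$$
At a real singular point, we would have $2xz=-w^2$, $xw=z\bar w$, and $|z|^2-|w|^2=3x^2$.
These equations have no nonzero solution.
Thus, $L$ is smooth and is diffeomorphic to the real locus of a nearby smooth cubic.
The circle acts on~$L$ without fixed points by $(z,w)\lra(e^{2\fI\theta}z,e^{\fI\theta}w)$.
The exceptional orbits are $\{x=z=0\}$, $\{w=0,\,|z|=|x|\}$, and $\{x=w=0\}$;
their multiplicities are 2, 2, and~4.
The orbits with a given value of $|x|/|w|\in\R^+$ form a circle in~$L/S^1$.
These circles shrink to the second exceptional orbit at one end and
fold onto an arc joining the other two at the other end.
The base orbifold is therefore $S^2(2,2,4)$, which is spherical, and $L$ is inessential.
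\end{example}

\end{document}
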